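\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ran}{\mathrm{ran}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\frA}{\mathfrak{A}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\seq}[1]{\langle #1 \rangle}
\newcommand{\norm}[1]{\Vert #1 \Vert}

\title[Spaces without unconditional basic sequences]
{Large reflexive spaces without unconditional basic sequences}
\author{Claude}
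\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the densities of reflexive Banach spaces which
contain no unconditional basic sequence: There is such a space of density $\ka$
if and only if $\ka$ does not have the free subset property.
In particular, such spaces exist in every density $\aleph_n$.
Their non-existence in density $\aleph_\om$ is equiconsistent with a measurable
cardinal, and the existence of any bound on their densities is equiconsistent
with an $\om$-Erd\H{o}s cardinal.
\end{abstract}
\maketitle

\section{Introduction}

A sequence $\seq{x_n \mid n<\om}$ of non-zero vectors in a Banach space is an
\emph{unconditional basic sequence} if there is a constant $C$ such that
$\norm{\sum \pm a_nx_n}\le C\norm{\sum a_nx_n}$ for all finite sums and all
choices of signs. Gowers-Maurey \cite{GM} constructed an infinite dimensional
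separable reflexive space with no such sequence. In a larger space there are
more sequences to choose from, and the problem becomes set theoretic.
The following results are known:
\begin{enumerate}
\item If $\ka\to(\om)^{<\om}_2$, then every Banach space of density $\ge\ka$
contains an unconditional basic sequence (Ketonen \cite{Ke}).
\item Relative to infinitely many measurable cardinals, it is consistent that
every Banach space of density $\ge\aleph_\om$ contains one
(Dodos, Lopez-Abad and Todorcevic \cite{DLT}).
\item Among the spaces which contain none, there is a reflexive space of density
$\aleph_1$ (Argyros, Lopez-Abad and Todorcevic \cite{ALT}), and a non-reflexive
space of density $2^{\aleph_0}$ (Argyros-Tolias \cite{AT}).
\item For each $n<\om$, there is a normalized weakly null sequence of length
$\om_n$ with no unconditional subsequence (Lopez-Abad and Todorcevic \cite{LT}).
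\end{enumerate}
Note that (4) concerns only the subsequences of one given sequence, and not the
whole space. As far as we know, the spaces in (3) are the largest examples which
have been constructed, even consistently. Thus \cite{DLT} and \cite{LT} leave the
following problem open.

\begin{question}
How large can a Banach space, or a reflexive one, without unconditional basic
sequences be? Is there a reflexive example of density $\aleph_2$?
Are large cardinals needed for results like (1) and (2)?
\end{question}

We answer this question in terms of a classical property of cardinals.

\begin{define}
An infinite cardinal $\ka$ has the \emph{free subset property}, denoted by
$\Fr(\ka)$, if for every $F:[\ka]^{<\om}\to[\ka]^{\le\om}$ there is an infinite
$M\subseteq\ka$ which is \emph{free}, that is, $F(s)\cap M\subseteq s$ for every
finite $s\subseteq M$.
\end{define}

\begin{thm}\label{thm1}
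For an infinite cardinal $\ka$, the following are equivalent:
\begin{enumerate}
\item $\Fr(\ka)$ holds.
\item Every normalized weakly null sequence of length $\ka$ has an infinite
unconditional subsequence.
\item Every reflexive Banach space of density $\ka$ contains an unconditional
basic sequence.
\end{enumerate}
\end{thm}

The new part is the construction of a space from the failure of $\Fr(\ka)$.
It shows that the cardinal $\aleph_\om$ in \cite{DLT} cannot be lowered, and
that large cardinals cannot be avoided.

\begin{thm}\label{thm2}
\begin{enumerate}
\item For every $n<\om$, there is a reflexive space of density $\aleph_n$
without unconditional basic sequences.
\item $\ZFC$+``every reflexive space of density $\aleph_\om$ contains an
unconditional basic sequence'' is equiconsistent with
$\ZFC$+``there is a measurable cardinal''.
\item $\ZFC$+``every Banach space of sufficiently large density contains an
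unconditional basic sequence'' is equiconsistent with
$\ZFC$+``there is an $\om$-Erd\H{o}s cardinal''.
If $L$ has no $\om$-Erd\H{o}s cardinal, then there are reflexive spaces of
every infinite density without unconditional basic sequences.
\end{enumerate}
\end{thm}

Our tree argument resembles one in Usuba's study of generically extendible cardinals
\cite{U}. There, following Bagaria-Gitman-Schindler \cite{BGS} and an old
argument of Silver, an embedding is regarded as a cofinal branch through a tree
of small partial maps, so that its existence becomes a matter of
ill-foundedness. Partial maps enter our problem through the coding of
Maurey-Rosenthal \cite{MR}. A natural number can record only finitely many
formulas about a finite subset of $\ka$. Hence a code determines a functional
only up to a finite map which looks like a piece of an embedding. We form a tree
from the pieces which could spoil the estimates, and we glue the pieces along a
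cofinal branch to actual embeddings. These turn out to be harmless. So the tree
is well-founded, and we construct the required vectors by recursion on its rank.
For Theorem \ref{thm2} (3), the absoluteness of ill-foundedness takes us down to
$L$, as in \cite{U}. The forcing constructions of \cite{U} are not used.

The analytic tools are adapted from earlier work. The norm and the estimates in
Section 4 follow Schlumprecht \cite{S} and \cite{GM}. Norming sets invariant
under a semigroup of operators appear in \cite{GM2}, and codings by isomorphism
types of finite configurations in \cite{ALT} and \cite{LT}. Lemma \ref{pairs} is
a form of the repeated averages of Argyros-Mercourakis-Tsarpalias \cite{AMT}.
The final passage to a diagonal subspace comes from \cite{DFJP} and
Argyros-Felouzis \cite{AF}.

In Section 2, we prove the easy implications of Theorem \ref{thm1} and derive
Theorem \ref{thm2}. In Sections 3 and 4, we define a space and prove its basic
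estimates. Section 5 contains the tree argument, and in Section 6 we finish the
proof.

Let us fix some conventions. Banach spaces are real and infinite dimensional.
A sequence $\seq{x_\alpha\mid\alpha<\ka}$ is \emph{weakly null} if
$\{\alpha\mid |x^*(x_\alpha)|>\eta\}$ is finite for every functional $x^*$ and
$\eta>0$. By the existence of an $\om$-Erd\H{o}s cardinal we mean that
$\ka\to(\om)^{<\om}_2$ for some $\ka$. The functions of a structure always have
positive finite arity. A subset of a structure is \emph{closed} if it is closed
under these functions, and $\cl(s)$ is the least closed set containing $s$.
So $\emptyset$ is closed. A \emph{partial isomorphism} is an isomorphism between
two closed sets.

\section{Free subsets}

In this section, we collect what we need about the free subset property.

\begin{fact}\label{free facts}
\begin{enumerate}
\item \textup{(Kuratowski \cite{Ku})} $\Fr(\aleph_n)$ fails for every $n<\om$.
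\item \textup{(Koepke \cite{Ko})} $\Fr(\aleph_\om)$ is equiconsistent with the
existence of a measurable cardinal.
\item \textup{(Devlin-Paris \cite{DP})} If $V=L$, then $\Fr(\ka)$ is equivalent to
$\ka\to(\om)^{<\om}_2$.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Theorem \ref{thm2} from Theorem \ref{thm1}]
(1) and (2) follow from Fact \ref{free facts}. For (3), one direction is
Ketonen's theorem. Conversely, suppose that every reflexive space of density
$\ka$ contains an unconditional basic sequence, so $\Fr(\ka)$ holds. Given a set
mapping $F$ in $L$, the tree of finite injective sequences with free range
belongs to $L$. It is ill-founded in $V$, hence in $L$. Thus $\Fr(\ka)$ holds in
$L$, and so does $\ka\to(\om)^{<\om}_2$.
\end{proof}

The next argument is of the kind used in \cite{DLT}.

\begin{prop}\label{easy}
In Theorem \ref{thm1}, \textup{(1)} implies \textup{(2)}, and \textup{(2)} implies
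\textup{(3)}.
\end{prop}
\begin{proof}
Assume (1), and let $\seq{x_\alpha\mid\alpha<\ka}$ be normalized and weakly null.
For a finite $s\subseteq\ka$, fix countably many functionals of norm one which
norm the span of $\{x_\alpha\mid\alpha\in s\}$. Let $F(s)$ be the countable set
of all $\alpha$ such that one of them does not vanish at $x_\alpha$.
If $M$ is free and $s\subseteq t\subseteq M$ are finite, then
$\norm{\sum_{\alpha\in s}a_\alpha x_\alpha}\le
\norm{\sum_{\alpha\in t}a_\alpha x_\alpha}$ for all scalars. This gives (2).

Assume (2). Then $\ka$ is uncountable by \cite{MR}. Let $X$ be reflexive with
density $\ka$. Fewer than $\ka$ functionals do not span a dense subspace of
$X^*$, so by reflexivity they vanish at a common unit vector. Hence we can choose
unit vectors $x_\alpha$ ($\alpha<\ka$) such that $x_\alpha$ is annihilated by a
set of functionals which norms the span of the earlier vectors. Every
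subsequence of type $\om$ is basic, hence weakly null by reflexivity. So the
whole sequence is weakly null, and (2) applies.
\end{proof}

We will use the failure of $\Fr(\ka)$ in the following form. The proof is a
standard minimality argument.

\begin{lemma}\label{artin}
If $\Fr(\ka)$ fails, then there is a structure $\frA$, consisting of $(\ka,<)$
and countably many functions, which has no infinite strictly decreasing sequence
of closed sets.
\end{lemma}
\begin{proof}
Let $F$ have no infinite free set. Take countably many functions on $\ka$ such
that the closure of each non-empty finite $s$ contains $F(s)\cup F(\emptyset)$.
Let $\frA$ have all functions which are definable without parameters from these
and $<$.

Call a sequence $\seq{\alpha_i}$ \emph{independent} if
$\alpha_i\notin\cl(\{\alpha_k\mid k>i\})$ for every $i$. Suppose
$A_0\supsetneq A_1\supsetneq\cdots$ are closed. Choosing
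$\alpha_i\in A_i\setminus A_{i+1}$, we get an infinite independent sequence.
Such sequences are exactly the cofinal branches of the tree of finite independent
sequences, so there is a lexicographically least one, $\seq{\alpha_i\mid i<\om}$.
It is increasing, because deleting a term preserves independence.

Since its range is not free, there are $i$ and a term $t$ with
$\alpha_i=t(\alpha_0,\dotsc,\alpha_{i-1},\vec\gamma)$, where $\vec\gamma$ lists
some $\alpha_k$ with $k>i$. Among the tuples $\vec\beta$ with
$\alpha_i=t(\vec\beta,\vec\gamma)$, take the least one, comparing first the
maxima and then lexicographically. Its entries are below $\alpha_i$, and they
lie in $\cl(\{\alpha_k\mid k\ge i\})$ by definability. One of them lies outside
$\cl(\{\alpha_k\mid k>i\})$, since $\alpha_i$ does. Replacing $\alpha_i$ by this
entry gives a smaller independent sequence, which is a contradiction.
\end{proof}

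From now on, we fix $\ka$ and $\frA$ as in this lemma. The closed sets are
well-founded under inclusion, so each closed set $A$ has the \emph{rank}
\[
\rho(A)=\sup\{\rho(B)+1\mid B\subsetneq A\text{ is closed}\}.
\]
Isomorphic closed sets have the same rank.

\section{The norm}

In this section, we define a Gowers-Maurey type sum of countably many copies of
$\ell_2(\ka)$.

Let $Z_0$ be the space of finitely supported real functions on $\om\times\ka$,
with the usual pairing $\seq{f,z}$. For $z\in Z_0$, the function $z(n,\cdot)$ is
its \emph{$n$-th row}. Let
\[
\supp(z)=\{n\mid\exists\alpha\ z(n,\alpha)\ne0\},\qquad
s(z)=\{\alpha\mid\exists n\ z(n,\alpha)\ne0\}.
\]
Vectors $z_1,z_2,\dotsc$ are \emph{successive}, written $z_1<z_2<\cdots$, if
$\supp(z_i)$ lies below $\supp(z_k)$ whenever $i<k$. A \emph{block sequence} is
an infinite sequence of successive non-zero vectors. For an interval
$E\subseteq\om$, let $Ez$ be the vector obtained by erasing the rows outside $E$.
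A partial injection $U$ on $\ka$ acts on $Z_0$ by $(Uz)(n,U(\alpha))=z(n,\alpha)$,
and $(Uz)(n,\beta)=0$ for $\beta\notin\ran(U)$.

\begin{define}
A \emph{system} $T$ of \emph{size} $N\ge1$ consists of, for each $1\le i\le N$,
a sign $\zeta_i$, a partial isomorphism $\pi_i$, and closed sets $D_{i,r}$
($1\le r<N$). Let $U_i$ be the restriction of $\pi_i$ to
$\dom(\pi_i)\setminus\bigcup_rD_{i,r}$, and put
\[
Tz=\frac1{\sqrt N}\sum_{i=1}^N\zeta_iU_iz .
\]
$T$ is \emph{disjoint on} $s\subseteq\ka$ if the images $U_i[s]$ are pairwise
disjoint.
\end{define}

For each partial isomorphism $\pi$, the operators $\pm\pi$ are systems of size
$1$, and they are disjoint on every set.

\begin{lemma}\label{compose}
Suppose $T$ is disjoint on $s(f)$.
\begin{enumerate}\item $T$ does not increase the $\ell_2$-norm or the $\ell_\infty$-norm of any
row of $f$.
\item If $T'$ is disjoint on $s(Tf)$, then $T'Tf=T''f$ for a system $T''$ which
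is disjoint on $s(f)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is clear. For (2), $U'_{i'}\circ U_i$ is the restriction of
$\pi'_{i'}\circ\pi_i$ obtained by removing the closed sets $D_{i,r}$ and
$\pi_i^{-1}[D'_{i',r'}]$. There are $(N-1)+(N'-1)\le NN'-1$ of them, so after
padding with empty sets we have a system of size $NN'$. It is disjoint on $s(f)$
because $s(Tf)=\bigcup_iU_i[s(f)]$.
\end{proof}

Let $n_0=2$, and for $j\ge1$ let
\[
m_j=n_{j-1}^2,\qquad b_j=2(2n_{j-1})^{m_j},\qquad n_j=2m_j^2\,n_{j-1}\,b_j .
\]
A \emph{functional} will mean, in Sections 3--6 unless a dual space is
mentioned, a member of $Z_0$ whose values are algebraic numbers.

Let $g_1<\dots<g_t$ be functionals and $l_1,\dotsc,l_t\in\om$. Let
$\alpha_1<\dots<\alpha_d$ enumerate $s(g_1+\dots+g_t)$. A \emph{code} of
$\seq{g_u,l_u\mid u\le t}$ consists of the following data:
\begin{itemize}
\item The numbers $d,l_1,\dotsc,l_t$ and the functions
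$(n,i)\mapsto g_u(n,\alpha_i)$ for $u\le t$.
\item A finite set $\Phi$ of quantifier-free formulas which are true of
$(\alpha_1,\dotsc,\alpha_d)$ in $\frA$.
\end{itemize}
A sequence has infinitely many codes, since $\Phi$ can be enlarged. There are
only countably many codes altogether. Fix an injection $\sigma$ from the set of
codes into $\{l\mid l\equiv2\bmod4\}$.

\begin{define}\label{K}
Let $K_0$ be the set of functionals $f$ such that, for some $n$, we have
$\supp(f)\subseteq\{n\}$, $\norm f_{\ell_2}\le2^n$, and
$\norm f_{\ell_\infty}\le2^{-n}$. Let $K_j$ ($j\ge1$) and
$K=\bigcup_{j\ge0}K_j$ be the least sets satisfying the following:
\begin{enumerate}
\item If $j\ge2$ is even, $d\le n_j$, and $f_1<\dots<f_d$ are in $K$, then
$m_j^{-1}(f_1+\dots+f_d)\in K_j$.
\item If $j$ is odd, $\seq{g_t,l_t\mid 1\le t\le n_j}$ is $j$-special,
$g=\sum_tg_t$, $E$ is an interval, and $T$ is disjoint on $s(Eg)$, then
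$m_j^{-1}TEg\in K_j$.
\end{enumerate}
Here the sequence is \emph{$j$-special} if $g_1<\dots<g_{n_j}$, $g_t\in K_{l_t}$,
$j<l_1<\dots<l_{n_j}$, $l_1\equiv0\bmod4$, and each $l_{t+1}$ is the value of
$\sigma$ at some code of $\seq{g_u,l_u\mid u\le t}$.
\end{define}

\begin{lemma}\label{closure}
Let $h\in K_j$.
\begin{enumerate}
\item $Eh\in K_j$ for every interval $E$, and $Th\in K_j$ for every $T$ which is
disjoint on $s(h)$.
\item If $j\ge1$, then $m_jh$ is a sum of at most $n_j$ successive members of $K$.
\item $\{n\}h\in K_0$ for every $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on the generation of $h$. Note that systems commute with
intervals. For (1), use Lemma \ref{compose} (1) if $j=0$, the induction
hypothesis if $j\ge2$ is even, and Lemma \ref{compose} (2) if $j$ is odd.
Then (2) follows, since $TEg=\sum_tTEg_t$. For (3), each non-zero row of $h$ is
$m_j^{-1}$ times a row of some $f_r$ or of some $TEg_t$.
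\end{proof}

For $z\in Z_0$, let $\norm z=\sup\{\seq{f,z}\mid f\in K\}$, and let $Z$ be the
completion of $Z_0$ in this norm. For $v\in\ell_2(\ka)$, let
\[
|v|_n=\sup\{\seq{f,v}\mid\norm f_{\ell_2}\le2^n,\ \norm f_{\ell_\infty}\le2^{-n}\}.
\]
This is an equivalent norm on $\ell_2(\ka)$. By Lemma \ref{closure}, we have
$\norm{Ez}\le\norm z$ for all intervals $E$, and
$\norm{\{n\}z}=|z(n,\cdot)|_n$. So the rows form a Schauder decomposition of $Z$
into the spaces $(\ell_2(\ka),|\cdot|_n)$.

For $M\ge1$, let $\norm z_M$ be the supremum of $\sum_r\norm{E_rz}$ over all
families of at most $M$ disjoint intervals, and let
$\norm z_\om=\sum_n\norm{\{n\}z}$. Then
\begin{align}
|\seq{h,z}|&\le m_j^{-1}\norm z_{n_j}\le m_j^{-1}\norm z_\om
&&\text{for $h\in K_j$, $j\ge1$,}\label{up}\\
\norm z&\ge m_j^{-1}\norm z_{n_j}&&\text{for even $j\ge2$.}\label{low}
\end{align}

\section{Rapid sequences}

In this section, we prove the estimates which do not depend on $\frA$.
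For vectors $x_i$ and an interval $I$ of indices, we write
$x_I=\sum_{i\in I}x_i$.

\begin{lemma}\label{split}
Let $x_1<\dots<x_d$ be non-zero with $\norm{x_i}\le1$, and let $a,b\ge0$.
If $\norm{x_I}\le a|I|+b$ for every interval $I$, then
$\norm{x_I}_M\le a|I|+M(b+2)$ for all $I$ and $M$.
\end{lemma}
\begin{proof}
Let $E_r$ be disjoint intervals, and
$I_r=\{i\in I\mid\supp(x_i)\subseteq E_r\}$. The $I_r$ are disjoint intervals,
and $\norm{E_rx_I}\le\norm{x_{I_r}}+2$.
\end{proof}

In particular, if $w$ is the average of $2M$ successive vectors of norm $\le1$,
then $\norm w_M\le2$.

\begin{lemma}\label{average}
For every $k\ge1$, the span of any block sequence contains a vector $y$ with
$\norm y\ge1/8$ and $\norm y_k\le1/2$.
\end{lemma}
\begin{proof}
It is enough to find $w_1<\dots<w_{2k}$ in the span with $\norm{w_i}\le1$ and
$\norm{\sum w_i}>k$, because then $y=\frac1{8k}\sum w_i$ works. Suppose there are
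none. By induction on $d$, a sum of $(2k)^d$ successive unit vectors of the span
has norm $\le k^d$. Take an even $j$ with $n_{j-1}\ge k$, and let $d=m_j$.
Since $(2k)^d\le n_j$, such a sum has norm $\ge(2k)^d/d>k^d$ by \eqref{low}.
This is a contradiction.
\end{proof}

\begin{define}
Let $j\ge1$. A sequence $x_1<\dots<x_{n_j}$ of non-zero vectors is
\emph{$j$-rapid} if there are $j<j_1<\dots<j_{n_j}$ such that, for every $i$,
\[
\norm{x_i}_{n_{j_i}}\le1\quad\text{and}\quad
\sum_{i'<i}\norm{x_{i'}}_\om\le m_{j_i}.
\]
In this case, the vector $\frac{m_j}{n_j}\sum_ix_i$ is called \emph{$j$-exact}.
\end{define}

\begin{lemma}\label{upper}
Let $\seq{x_i}$ be $j$-rapid and $\tau\ge m_j^{-2}$. Suppose
$|\seq{h,x_I}|\le\tau|I|+2$ for all $h\in K_j$ and intervals $I$.
Then $\norm{x_I}\le\tau|I|+b_j$ for every interval $I$.
\end{lemma}
\begin{proof}
First we observe that
\begin{equation}\label{high}
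|\seq{h,x_I}|\le|I|/m_l+2\quad\text{for $h\in K_l$, $l>j$.}
\end{equation}
By \eqref{up}, each $x_i$ with $j_i\ge l$ contributes at most $1/m_l$.
If $i$ is the largest index with $j_i<l$, then $x_i$ contributes at most $1$,
and the earlier vectors together contribute at most $m_{j_i}/m_l\le1$.
This proves \eqref{high}.

Now we show by induction on $d$ that
\[
\norm{x_I}\le\max(\tau,2^{-d})\,|I|+2(2n_{j-1})^d
\quad\text{for every interval $I$.}
\]
This is clear for $d=0$. For the step to $d+1$, take $h\in K_l$. If $l=0$, then
$|\seq{h,x_I}|\le1$. If $l\ge j$, then $|\seq{h,x_I}|\le\tau|I|+2$, by the
assumption or by \eqref{high} and $m_{j+1}\ge m_j^2$. If $1\le l<j$, then
\eqref{up} and Lemma \ref{split} give
\[
|\seq{h,x_I}|\le\tfrac12\bigl(\max(\tau,2^{-d})\,|I|
+n_{j-1}(2(2n_{j-1})^d+2)\bigr),
\]
which is within the required bound. Finally take $d=m_j$, and note that
$2^{-m_j}\le m_j^{-2}$.
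\end{proof}

\begin{cor}\label{exact}
Let $x$ be $j$-exact.
\begin{enumerate}
\item $\norm x_{n_{j-1}}\le1+1/m_j$.
\item If $h\in K_l$ and $1\le l\ne j$, then $|\seq{h,x}|\le2/\min(m_l,m_j)$.
\end{enumerate}
\end{cor}
\begin{proof}
By \eqref{up}, Lemma \ref{upper} applies with $\tau=1/m_j$. So Lemma \ref{split}
gives $\norm x_{n_{j-1}}\le1+m_jn_{j-1}(b_j+2)/n_j\le1+1/m_j$.
For $l<j$, (2) follows from (1) and \eqref{up}. For $l>j$, \eqref{high} gives
$|\seq{h,x}|\le m_j/m_l+2m_j/n_j\le2/m_j$.
\end{proof}

\begin{prop}\label{reflexive}
$Z$ is reflexive.
\end{prop}
\begin{proof}
A space with a shrinking and boundedly complete Schauder decomposition into
reflexive spaces is reflexive (Sanders \cite{Sa}). Our decomposition is boundedly
complete by \eqref{low}, since $n_j/m_j\to\infty$. Suppose it is not shrinking.
Then there are $z^*\in Z^*$ of norm one, $\eta>0$, and a normalized block
sequence on which $z^*\ge\eta$. For each $j$, the halves of suitable long
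averages of this sequence form a $j$-rapid sequence. Its exact vector $x$
satisfies $m_j\eta/2\le z^*(x)\le2$, which is impossible for large $j$.
\end{proof}

\section{A well-founded tree}

Throughout this section, let $Y$ be the span of a fixed block sequence.
We find vectors in $Y$ and functionals on which we can control all systems at
once.

By Lemma \ref{average}, take $y_1<y_2<\cdots$ in $Y$ with $\norm{y_k}\ge1/8$ and
$\norm{y_k}_k\le1/2$. These conditions persist when we pass to a subsequence and
renumber. Let $\Gamma=\cl(\bigcup_ks(y_k))$, which is countable. Call a closed
set $A\subseteq\Gamma$ \emph{null} if
\[
\lim_{k\to\infty}\ \sup\{|\seq{f,y_k}|\mid f\in K,\ s(f)\subseteq A\}=0 .
\]
$\Gamma$ is not null, because the identity on $\Gamma$ is a partial isomorphism.
Fix a non-null closed set $H\subseteq\Gamma$ of the least rank. Passing to a
subsequence, we can take $\varepsilon>0$ and $f_k\in K$ such that
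\[
s(f_k)\subseteq H,\qquad\seq{f_k,y_k}\ge\varepsilon,
\]
and $\supp(f_k)$ is contained in the least interval containing $\supp(y_k)$.
The closed subsets of $\Gamma$ of rank $<\rho(H)$ remain null.

Let $P$ be the set of partial isomorphisms with domain $\subseteq H$ and range
$\subseteq\Gamma$. Let $\Pi=\{\pi\in P\mid\dom(\pi)=H\}$, which is the set of
embeddings of $H$ into $\Gamma$. For a partial injection or a system $U$, put
\[
a_k(U)=\seq{Uf_k,y_k}.
\]
If a system $T$ is disjoint on $s(f_k)$, then $Tf_k\in K$, so $|a_k(T)|\le1/2$.

\begin{lemma}\label{null}
Let $\pi\in P$, let $D_1,\dotsc,D_r\subseteq H$ be closed, and let $U$ be the
restriction of $\pi$ to $\dom(\pi)\setminus(D_1\cup\dots\cup D_r)$.
If $\pi\in\Pi$ and no $D_u$ equals $H$, then $a_k(U)-a_k(\pi)\to0$.
Otherwise $a_k(U)\to0$.
\end{lemma}
\begin{proof}
If $\pi'\in P\setminus\Pi$, then $\rho(\ran(\pi'))=\rho(\dom(\pi'))<\rho(H)$.
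So $\ran(\pi')$ is null, and $a_k(\pi')\to0$ because $\pi'f_k\in K$.
By inclusion-exclusion, the operator $U-\pi$ is a finite signed sum of the
restrictions of $\pi$ to intersections of some of the $D_u$. If no $D_u$ equals
$H$, these restrictions are in $P\setminus\Pi$. If some $D_u$ equals $H$, then
$U$ is empty.
\end{proof}

The set $\Pi$ may be uncountable. We allowed systems of size $>1$ in order to
show that only a few of its members matter.

\begin{lemma}\label{limit}
After passing to a subsequence, $a(\pi)=\lim_ka_k(\pi)$ exists for every
$\pi\in\Pi$, and
\begin{equation}\label{sqrt}
\sum_{\pi\in Q}|a(\pi)|\le\sqrt{|Q|}\quad\text{for every finite $Q\subseteq\Pi$.}
\end{equation}
\end{lemma}
\begin{proof}
Let $\pi_1,\dotsc,\pi_N\in\Pi$ be distinct. If
$\ran(\pi_i)\subseteq\ran(\pi_{i'})$, then the two ranges are equal since they
have the same rank, and then $i=i'$ since embeddings preserve the well-order.
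So, for $i\ne i'$, the closed set $\pi_i^{-1}[\ran(\pi_{i'})]$ is a proper subset
of $H$. Removing these $N-1$ sets from the domain of $\pi_i$, we get maps with
pairwise disjoint ranges. With any choice of signs they form a system which is
disjoint on $H$. By Lemma \ref{null},
\[
\limsup_k\sum_{i=1}^N|a_k(\pi_i)|\le\sqrt N .
\]

Fix $\eta>0$. If there is $\pi\in\Pi$ such that $a_k(\pi)$ diverges and
$\limsup_k|a_k(\pi)|>\eta$, pass to a subsequence on which $a_k(\pi)$ converges
to a number of absolute value $>\eta$. By the inequality above, this can be
repeated at most $\eta^{-2}$ times. Do this for $\eta=1,\frac12,\frac13,\dotsc$,
and take a diagonal subsequence.
\end{proof}

For the rest of this section, fix $\delta>0$. Note that $\varepsilon$ does not
depend on $\delta$. By \eqref{sqrt}, the set
\[
\Pi_N=\{\pi\in\Pi\mid|a(\pi)|\ge\delta/N\}
\]
is finite for each $N\ge1$. Fix finite sets $S_1\subseteq S_2\subseteq\cdots$
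with union $H$, and $k_N\ge N$ such that distinct members of $\Pi_N$ differ on
$S_{k_N}$.

A system $T$ is \emph{local} if all $\pi_i$ are in $P$ and all $D_{i,r}$ are
subsets of $H$. For such a $T$, we define a prediction $c_k(T)$ of the value
$a_k(T)$. It treats finite pieces of embeddings as if they were the whole
embeddings.

\begin{define}
Let $T$ be a local system of size $N$, and $\pi\in\Pi_N$. We say that $i$
\emph{follows $\pi$ at $k$} if $k\ge k_N$, $\pi\restriction S_k\subseteq\pi_i$,
and $S_k\not\subseteq D_{i,r}$ for every $r$. Let $w_k(\pi)=\zeta_i$ for the
least such $i$, and $w_k(\pi)=0$ if there is none. Put
\[
c_k(T)=\frac1{\sqrt N}\sum_{\pi\in\Pi_N}a(\pi)\,w_k(\pi).
\]
\end{define}

\begin{lemma}\label{osc}
Let $T$ be local, $I$ a finite interval, and $\seq{k(t)\mid t\in I}$ increasing.
Then $|\sum_{t\in I}(-1)^tc_{k(t)}(T)|\le\sqrt{2|I|}$.
In particular, $|c_k(T)|\le\sqrt2$.
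\end{lemma}
\begin{proof}
Let $N_\pi$ be the number of $i$ which follow $\pi$ at some $k$. By the choice of
$k_N$, each $i$ is counted for at most one $\pi$, so $\sum_\pi N_\pi\le N$.
For fixed $i$ and $\pi$, the set of $k$ at which $i$ follows $\pi$ is an
interval. Hence $\{k\mid w_k(\pi)\ne0\}$ splits into at most $2N_\pi$ intervals
on which $w_k(\pi)$ is constant. Each of them contributes at most $1$ to an
alternating sum, so
\[
\Bigl|\sum_{t\in I}(-1)^tw_{k(t)}(\pi)\Bigr|\le\min(|I|,2N_\pi).
\]
Let $Q_u=\{\pi\in\Pi_N\mid2N_\pi\ge u\}$ for $u\ge1$. Then $\sum_u|Q_u|\le2N$.
By \eqref{sqrt} and the Cauchy-Schwarz inequality,
\[
\sum_{\pi\in\Pi_N}|a(\pi)|\min(|I|,2N_\pi)
=\sum_{u=1}^{|I|}\sum_{\pi\in Q_u}|a(\pi)|
\le\sum_{u=1}^{|I|}\sqrt{|Q_u|}\le\sqrt{2N|I|}.\qedhere
\]
\end{proof}

We regard a non-empty hereditary family of finite sets of positive integers as a
tree under end-extension. Let $\calG_\delta$ be the family of all finite $F$ for
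which there is a local system $T$ such that
\begin{equation}\label{bad}
\text{$T$ is disjoint on $s(f_k)$}\quad\text{and}\quad|a_k(T)-c_k(T)|\ge2\delta
\end{equation}
for every $k\in F$. So $\calG_\delta$ is the tree of failures of the prediction.

\begin{prop}\label{wf}
$\calG_\delta$ is well-founded.
\end{prop}
\begin{proof}
Suppose not. Then there are an infinite set $B$ and local systems $T^m$ ($m\ge1$)
such that $T^m$ satisfies \eqref{bad} for the first $m$ elements of $B$.

\begin{claim}
There is a single local system $T$ which satisfies \eqref{bad} for all $k\in B$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $k=\min B$, and let $N$ be the size of $T^m$. By disjointness,
$|a_k(T^m)|\le N^{-1/2}\norm{f_k}_{\ell_\infty}\norm{y_k}_{\ell_1}$.
Moreover $c_k(T^m)=0$ if $N>k$. So the sizes of the $T^m$ are bounded.
By thinning out, we may assume that the size $N$ and the signs do not depend on
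$m$. Since $\Gamma$ is countable, we may also assume that the sets
$\pi_i^m\subseteq H\times\Gamma$ and $D^m_{i,r}\subseteq H$ converge pointwise
to sets $\pi_i$ and $D_{i,r}$.

Each $D_{i,r}$ is closed. Each $\pi_i$ is an order-preserving partial function
whose graph is closed under the coordinatewise application of the functions of
$\frA$, because these conditions pass to pointwise limits. Hence $\pi_i\in P$,
and we have a local system $T$. For a fixed $k$, condition \eqref{bad} holds for
all but finitely many $T^m$. The values $a_k$ and $c_k$ depend on finitely many
membership questions, and a failure of disjointness is witnessed by finitely
many. Therefore \eqref{bad} holds for $T$.
\end{proof}

Call $i$ \emph{full} if $\pi_i\in\Pi$ and no $D_{i,r}$ equals $H$.
By Lemma \ref{null},
\[
\lim_ka_k(T)=\frac1{\sqrt N}\sum_{i\text{ full}}\zeta_i\,a(\pi_i).
\]
For all large $k$, an index $i$ follows $\pi\in\Pi_N$ at $k$ if and only if $i$
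is full and $\pi_i=\pi$. There is at most one such $i$ for each $\pi\in\Pi_N$.
Indeed, suppose $i\ne i'$ are two of them. For $k\in B$, disjointness implies
that $s(f_k)$ is covered by the sets $D_{i,r}$ and $D_{i',r}$. Then $a(\pi)=0$ by
Lemma \ref{null}, contradicting $\pi\in\Pi_N$. So, for all large $k$,
\[
c_k(T)=\frac1{\sqrt N}\sum_{i\text{ full},\ \pi_i\in\Pi_N}\zeta_i\,a(\pi_i).
\]
The two sums differ by at most $N$ terms, each of absolute value $<\delta/N$.
Hence $\lim_k|a_k(T)-c_k(T)|\le\delta$, which contradicts the claim.
\end{proof}

Next we turn the rank of this tree into vectors. We say that $(g,x)$ is a
\emph{pair} with \emph{index set} $R$ if $R$ is finite,
\[
g=\sum_{k\in R}\beta_kf_k\in K,\qquad x=\sum_{k\in R}\gamma_ky_k,
\qquad\beta_k,\gamma_k>0,
\]
and the numbers $p(k)=\beta_k\gamma_k$ sum to $1$. We regard $p$ as a probability
measure, and call it the \emph{distribution} of the pair. Since systems act row
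by row, we have
\begin{equation}\label{bilinear}
\seq{g,x}\ge\varepsilon\quad\text{and}\quad
\seq{Tg,x}=\sum_{k\in R}p(k)\,a_k(T)\ \text{ for every system $T$.}
\end{equation}
Suppose $l\ge2$ is even and $(g_i,x_i)$ ($1\le i\le n_l$) are pairs with
successive index sets. Their \emph{$l$-average} is
\[
\Bigl(\frac1{m_l}\sum_ig_i,\ \frac{m_l}{n_l}\sum_ix_i\Bigr).
\]
It is a pair, its functional is in $K_l$, and its distribution is the average of
the given distributions.

\begin{lemma}\label{pairs}
Let $\calG$ be a well-founded non-empty hereditary family. For all $c>1/2$,
$\eta>0$ and $M\ge1$, there is a pair $(g,x)$ with index set above $M$ such that
$\norm x_M\le c$, and its distribution satisfies $p(F)\le\eta$ for every
$F\in\calG$.
\end{lemma}
\begin{proof}
We use induction on the rank of $\calG$. If $\calG=\{\emptyset\}$, take
$(f_k,y_k)$ for some $k>M$. Otherwise, for $q<\om$ let
\[
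\calG^q=\{\emptyset\}\cup
\{F\ne\emptyset\mid\exists k\le q\ (k<\min F\text{ and }\{k\}\cup F\in\calG)\}.
\]
This family is hereditary. It is a finite union of trees of smaller rank than
$\calG$, so it has smaller rank.

Take $c'$ with $1/2<c'<c$, and an even $l$ such that $n_{l-1}\ge M$,
$1/n_l\le\eta/2$, and $c'(1+1/m_l)\le c$. Using the induction hypothesis
repeatedly with $c'$, $\eta/2$, and larger and larger values of $M$, choose pairs
$(g_i,x_i)$ ($1\le i\le n_l$) with index sets $M<R_1<R_2<\cdots$ and
distributions $p_i$ so that:
\begin{enumerate}
\item $\seq{x_i/c'}$ is $l$-rapid.
\item If $i>1$ and $q=\max R_{i-1}$, then $p_i(F)\le\eta/2$ for all $F\in\calG^q$.
\end{enumerate}
Let $(g,x)$ be their $l$-average. We have $\norm x_M\le c$ by Corollary
\ref{exact}. Suppose $F\in\calG$, and let $i$ be the least index with
$F\cap R_i\ne\emptyset$. For $i'>i$, condition (2) applies to $F\cap R_{i'}$, so
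$p_{i'}(F)\le\eta/2$. Thus $p(F)\le1/n_l+\eta/2\le\eta$.
\end{proof}

\begin{cor}\label{good}
For every even $l\ge2$ and every $M$, there is a pair $(g,x)$ with index set
above $M$ and distribution $p$ such that $g\in K_l$, $x$ is $l$-exact, and
\[
\Bigl|\seq{Tg,x}-\sum_kp(k)\,c_k(T)\Bigr|\le4\delta
\]
for every local system $T$ which is disjoint on $s(g)$.
\end{cor}
\begin{proof}
Apply Lemma \ref{pairs} to $\calG_\delta$ with $c=1$ and $\eta=\delta$, to get
$n_l$ pairs whose vectors form an $l$-rapid sequence. Let $(g,x)$ be their
$l$-average. Given $T$, the set of $k$ in the index set with
$|a_k(T)-c_k(T)|\ge2\delta$ belongs to $\calG_\delta$, so its measure is at most
$\delta$. On this set, $|a_k(T)-c_k(T)|\le1/2+\sqrt2<2$. Now use
\eqref{bilinear}.
\end{proof}

Finally, we show that finitely many formulas suffice to reduce arbitrary systems
to local ones. We identify a finite subset of $\ka$ with its increasing
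enumeration.

\begin{lemma}\label{localize}
Let $s\subseteq H$ and $s'\subseteq\Gamma$ be finite. There is a finite set
$\Phi$ of quantifier-free formulas true of $s$ with the following property:
If an injection $\varphi:s\to\ka$ preserves the formulas in $\Phi$ and $T$ is any
system, then there is a local system $T'$ with the same size and signs such that,
for every $i$,
\[
(U_i\circ\varphi)\cap(s\times s')\ \subseteq\ U'_i\restriction s\ \subseteq\
U_i\circ\varphi .
\]
\end{lemma}
\begin{proof}
Put the following formulas into $\Phi$:
\begin{enumerate}
\item[(a)] For each $u\subseteq s$ and $\alpha\in s\cap\cl(u)$, a true equation
which expresses $\alpha$ as a term in $u$.
\item[(b)] For each $u\subseteq s$ and each $e:u\to s'$ which does not extend to
a partial isomorphism, a quantifier-free formula which is true of $u$ and is not
preserved by $e$.
\end{enumerate}
Given $\varphi$ and $T$, let $e_i=(\pi_i\circ\varphi)\cap(s\times s')$. Since
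$\pi_i$ preserves quantifier-free formulas, (b) shows that $e_i$ extends to a
partial isomorphism $\pi'_i$ with domain $\cl(\dom(e_i))$. Then $\pi_i'\in P$,
and $\pi'_i\restriction s\subseteq\pi_i\circ\varphi$ by (a).
Let $D'_{i,r}=\cl(\varphi^{-1}[D_{i,r}])$. By (a) again,
$s\cap D'_{i,r}=\varphi^{-1}[D_{i,r}]$. These data define the required system.
\end{proof}

\section{Proof of the main theorem}

In this section, we show that $Z$ has no unconditional block sequence, and then
we pass to a subspace in which only block sequences matter.

\begin{prop}\label{block}
No block sequence in $Z_0$ is unconditional.
\end{prop}
\begin{proof}
Let $Y$ be the span of a block sequence, and use the notation of Section 5.
Given $\delta>0$, take an odd $j$ with $m_j\ge1/\delta$. We will find
$x_1<\dots<x_{n_j}$ in $Y$ such that
\begin{equation}\label{goal}
\Bigl\Vert\sum_tx_t\Bigr\Vert\ge\varepsilon\,\frac{n_j}{m_j}
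\quad\text{and}\quad
\Bigl\Vert\sum_t(-1)^tx_t\Bigr\Vert\le8\delta\,\frac{n_j}{m_j}.
\end{equation}
This is enough, since $\varepsilon$ does not depend on $\delta$.

Take $l_1>j+1$ with $l_1\equiv0\bmod4$. Given $l_t$, let $(g_t,x_t)$ be a pair
from Corollary \ref{good} for $l=l_t$, with index set above the previous ones,
and let $p_t$ be its distribution. Apply Lemma \ref{localize} to
$s(g_1+\dots+g_t)$ and $s(x_1+\dots+x_t)$ to get $\Phi_t$. Let $l_{t+1}$ be the
value of $\sigma$ at a code of $\seq{g_u,l_u\mid u\le t}$ whose set of formulas
contains $\Phi_t$. There are infinitely many such codes, so we can require that
$l_{t+1}>l_t$ and $m_{l_{t+1}-1}\ge\sum_{u\le t}\norm{x_u}_\om$.

The sequence $\seq{g_t,l_t\mid1\le t\le n_j}$ is $j$-special. Hence
$m_j^{-1}\sum_tg_t\in K$, and this functional gives the first half of
\eqref{goal}.

\begin{claim}
For every $h\in K_j$ and interval $I$,
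\[
m_j\Bigl|\sum_{t\in I}(-1)^t\seq{h,x_t}\Bigr|\le8+4\delta|I|+\sqrt{2|I|}.
\]
\end{claim}
\begin{proof}[Proof of Claim]
Write $m_jh=\sum_uh_u$ with $h_u=TEg'_u$, where $\seq{g'_u,l'_u}$ is $j$-special
and $T$ is disjoint on $s(E\sum_ug'_u)$. We have $h_u\in K_{l'_u}$ by Lemma
\ref{closure}. If $l'_u\ne l_t$, then
$|\seq{h_u,x_t}|\le2/m_{j+1}=2/n_j^2$ by Corollary \ref{exact}. So these terms
together contribute at most $2$.

If $l'_u=l_t$, then $u=t$. This is because $l_1$ and $l_1'$ are not in the range
of $\sigma$, the map $\sigma$ is injective, and a code determines the length of
the sequence. We may assume that there is a largest $q$ with $l'_q=l_q$.
If $q=1$, only one term remains, and it is at most $\norm{x_1}\le2$ in absolute
value. So suppose $q>1$. Then the first $q-1$ terms of the two special sequences
have a common code whose set of formulas contains $\Phi_{q-1}$. Hence there is an
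injection $\varphi:s(g_1+\dots+g_{q-1})\to\ka$ which preserves $\Phi_{q-1}$, such
that $g'_t=\varphi g_t$ and $l'_t=l_t$ for all $t<q$.

Let $J=\{t\in I\mid t<q,\ \supp(g_t)\subseteq E\}$, which is an interval. Among
the terms $\seq{h_t,x_t}$ with $t\le q$ and $t\in I\setminus J$, at most three
are non-zero, namely the one with $t=q$ and two which are cut by $E$. They
contribute at most $6$.

Take a local system $T'$ for $\varphi$ and $T$ by Lemma \ref{localize}, and let
$t\in J$. Since $T$ is disjoint on $s(g'_t)=\varphi[s(g_t)]$, the system $T'$ is
disjoint on $s(g_t)$. Moreover
$\seq{h_t,x_t}=\seq{T\varphi g_t,x_t}=\seq{T'g_t,x_t}$. By Corollary \ref{good},
\[
\Bigl|\sum_{t\in J}(-1)^t\seq{h_t,x_t}\Bigr|\le4\delta|J|+
\Bigl|\sum_{t\in J}(-1)^t\sum_kp_t(k)\,c_k(T')\Bigr|.
\]
The last double sum is the average of the sums
$\sum_{t\in J}(-1)^tc_{k(t)}(T')$ with respect to the product of the measures
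$p_t$. So its absolute value is at most $\sqrt{2|J|}$ by Lemma \ref{osc}.
\end{proof}

Let $z_t=(-1)^tx_t/2$. By Corollary \ref{exact} and the choice of the $l_t$, the
sequence $\seq{z_t}$ is $j$-rapid, as witnessed by $j_t=l_t-1$. Since
$\sqrt{2|I|}\le\delta|I|+1/\delta$ and $m_j\ge\max(4,1/\delta)$, the claim gives
\[
|\seq{h,z_I}|\le\frac{3\delta}{m_j}|I|+2
\]
for all $h\in K_j$ and intervals $I$. So Lemma \ref{upper} applies with
$\tau=3\delta/m_j$. Because $b_j\le n_j/m_j^2\le\delta n_j/m_j$, we obtain
$\norm{\sum_tz_t}\le4\delta n_j/m_j$. This is the second half of \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition \ref{easy}, it remains to refute (3) when $\Fr(\ka)$ fails.
Take $\frA$ from Lemma \ref{artin}, and let $Z$ be the resulting space.
If $v$ is a finitely supported function on $\ka$, then
$|v|_n\le2^{-n}\norm v_{\ell_1}$. So there is $\hat v\in Z$ all of whose rows
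equal $v$. Let $X\subseteq Z$ be the closure of the set of these vectors.

$X$ is reflexive by Proposition \ref{reflexive}. It is generated by the vectors
$\hat e_\alpha$ for the unit vectors $e_\alpha$ ($\alpha<\ka$), and these have
mutual distances $\ge1$. So $X$ has density $\ka$. All rows of a vector $x\in X$
are equal to a single $Jx\in\ell_2(\ka)$, and $J$ is a bounded injective
operator.

$J$ is not bounded below on any infinite dimensional subspace $W$ of $X$.
Indeed, fix $n$. Since $c_0$ has no subspace isomorphic to $\ell_2$, there is
$x\in W$ with $\norm{Jx}_{\ell_2}=1$ and $\norm{Jx}_{\ell_\infty}\le4^{-n}$.
Testing against $2^nJx$, we get $\norm x\ge|Jx|_n\ge2^n$.

Now suppose $X$ contains an unconditional basic sequence. By the previous
paragraph, it has a normalized block basis $\seq{w_i}$ with
$\norm{Jw_i}_{\ell_2}\to0$, and $\seq{w_i}$ is also unconditional. For each $n$,
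the $n$-th row of $w_i$ tends to $0$. By the usual gliding hump argument, a
subsequence of $\seq{w_i}$ is equivalent to a block sequence in $Z_0$.
This contradicts Proposition \ref{block}.
\end{proof}

Our positive result, Proposition \ref{easy}, depends on reflexivity. For
arbitrary Banach spaces of density $\aleph_\om$, Theorem \ref{thm2} gives one
measurable cardinal as a lower bound, while the model of \cite{DLT} uses
infinitely many. We do not know how to close this gap.

\begin{question}
Is one measurable cardinal enough for the consistency of the statement that every
Banach space of density $\aleph_\om$ contains an unconditional basic sequence?
\end{question}

\end{document}
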